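\documentclass[letterpaper]{article}

\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[algo2e,ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\zin}{z^{\mathrm{in}}}
\newcommand{\zout}{z^{\mathrm{out}}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Constant-Factor Approximation for Steiner Network\\ in Almost-Linear Time}
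\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
The Steiner Network problem asks for a cheapest multiset of edges that provides a prescribed number of edge-disjoint paths between each of $k$ given pairs of vertices.
Iterative rounding gives a $2$-approximation, but it solves a long sequence of linear programs, and the known fast algorithms lose a logarithmic factor.
We give a deterministic constant-factor approximation algorithm that runs in time $(m+k)^{1+o(1)}$ on graphs with $m$ edges and polynomially bounded costs and requirements.
Its main work is a polylogarithmic number of minimum-cost flow computations, and it can also be implemented in RNC.
As a consequence, network design with an arbitrary proper cut-requirement function can be approximated within a constant factor by solving a single linear program, which answers a question of Feldmann, K\"onemann, Pashkovich, and Sanit\`a (2016).
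Our constant is large, and our results rely on the possibility of buying several copies of an edge.
\end{abstract}

\section{Introduction}

A network that has to survive link failures needs several disjoint routes between its important sites, and different pairs of sites usually call for different amounts of protection. Designing a cheap network of this kind is one of the central problems in approximation algorithms. If any polynomial running time is acceptable, the iterative rounding algorithm of \citet{Jain01} finds a solution within a factor of $2$ of the optimum.

Much less is known when the running time matters. If every pair needs just one path, we get the Steiner Forest problem, for which the primal-dual method gives a $2$-approximation \citep{AKR95,GW95} and essentially the same ratio is possible in near-linear time \citep{CHLP01}. For requirements up to $R$, \citet{AKR95} solve one Steiner Forest instance for each power of two, which gives ratio $O(\log R)$. To our knowledge, iterative rounding has remained the only way to remove the logarithm. It fixes as little as one variable at a time and then solves a new linear program.

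\citet{WS11} list a primal-dual $2$-approximation for survivable network design among their ten open problems. As an intermediate step, \citet{FKPS16} ask for \emph{any} constant ratio with a constant number of linear programs. \citet{CHNSSY22} point to the same repeated solving of linear programs as a main obstacle to fast algorithms in this area.

\subsection{Our contribution}

We show that a constant approximation ratio can be achieved in almost-linear time, using only shortest paths, spanning trees, and network flows. We work in the model of \citet{AKR95} and \citet{FKPS16}, where an edge can be bought repeatedly.

\begin{definition}[Steiner Network]
We are given a connected undirected graph $G=(V,E)$ with $n$ vertices, $m$ edges, and non-negative integer edge costs $c$, together with $k$ demands $(s_i,t_i,r_i)$, where $s_i,t_i\in V$ and the requirement $r_i$ is a positive integer. The task is to find multiplicities $x\in\mathbb{Z}_{\ge0}^E$ of minimum cost $\sum_e c(e)x(e)$ such that the multigraph with $x(e)$ copies of each edge $e$ contains $r_i$ edge-disjoint paths between $s_i$ and $t_i$, for every $i$.
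\end{definition}

Paths of different demands may overlap. A fast algorithm for this problem has to overcome two difficulties.

\emph{(1) Demands with different requirements have to share edges.}
Let $G_0$ be a single edge $st$ of cost $1$, and obtain $G_j$ from $G_{j-1}$ by replacing each edge with two parallel paths, each consisting of two edges of half the cost. In $G_J$, ask for $2^{J-j}$ paths between $s$ and every other vertex of $G_j$, for all $j\le J$. One copy of $G_J$ is a feasible solution of cost $2^J$. However, $G_j$ has at least $4^j/2$ vertices at mutual distances at least $2^{-j}$, so the demands of any single $j$ already cost at least $2^{J-2}$. Paying for each requirement separately thus loses a factor $\Omega(\log R)$. Our algorithm gives a discount to long routes that pass close to terminals with short-range needs. We prove that the discounts needed to attract enough routes are, in total, bounded by the optimum.

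\emph{(2) A fractional solution cannot be rounded edge by edge.}
A unit of flow may be spread over many long paths, in which case independent sampling destroys all of them. We replace the cut constraints by a local condition: certain terminals must lie on sufficiently many sufficiently long walks, no matter where these walks lead. This condition can be expressed by a few single-commodity flows, and flows are easy to round. We then show that any family of walks satisfying it can be completed to a feasible network at a proportional cost.

\subsection{Our results in more detail}

We compare our solutions with the standard cut relaxation
\begin{equation}\label{eq:lp}
\LP:=\min\Big\{\sum_{e\in E}c(e)x(e)\ \Big|\ x\ge0,\ \ x(\delta(S))\ge r_i\text{ whenever }|S\cap\{s_i,t_i\}|=1\Big\},
\end{equation}
where $\delta(S)$ is the set of edges with exactly one endpoint in $S\subseteq V$.

\paragraph{Almost-linear time.}
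Our main result, Theorem~\ref{thm:main}, is a deterministic algorithm that finds a feasible network of cost $O(\LP)$. For polynomially bounded costs and requirements it runs in time
\[(m+k)^{1+o(1)}.\]
The algorithm has three steps. In Section~\ref{sec:links} we decide how long the walks through each terminal should be. In Section~\ref{sec:walks} we find the walks, and we bound their cost using a lower bound on $\LP$ proved in Section~\ref{sec:lower}. In Section~\ref{sec:complete} we complete the walks to a feasible network.

\paragraph{A single linear program.}
\citet{FKPS16} pose their question for the more general problem in which every cut $S$ must be crossed by $f(S)$ edges, for a \emph{proper} function $f$. Corollary~\ref{cor:proper} shows that any fractional solution to this problem can be rounded with a constant loss by a combinatorial polynomial-time algorithm. Hence it suffices to solve the relaxation once.

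\paragraph{Parallel algorithm.}
Our algorithm has only a polylogarithmic number of dependent steps. Corollary~\ref{cor:rnc} turns this into a constant-factor approximation in RNC, that is, in randomized polylogarithmic time with polynomially many processors.

\subsection{Further remarks on our setting}

\paragraph{Limitations.}
The ratio that we prove is below $10^7$, and we have not tried to optimize it. The improvement over $O(\log R)$ is therefore asymptotic. Unlike Jain's algorithm, ours does not handle upper bounds on the multiplicities. In particular, we do not resolve the problem of \citet{WS11}.

\paragraph{Counting linear programs.}
Like \citet{FKPS16}, whose own algorithm computes many minimum cuts, we treat classical network flow algorithms as combinatorial subroutines. For pairwise requirements we never solve \eqref{eq:lp}, not even approximately. It appears only in the analysis.

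\subsection{Related work}

\paragraph{Network design with non-uniform requirements.}
For the model with repeated edges, logarithmic ratios were given by \citet{GB93}, \citet{AKR95}, \citet{GW95}, and \citet{AG94}. The last of these bounds is logarithmic in the number of terminals, and \citet{Umboh15} achieves such a bound even online. When each edge can be bought only once, \citet{GGPSTW94} obtain ratio $O(\log R)$ by the primal-dual method; see \citet{GGW98} for an efficient implementation of this approach. The $2$-approximation of \citet{Jain01} applies to both models. \citet{FKPS16} implement it with multiplicative weights and ratio $2+\epsilon$. They solve $O(m^2)$ linear programs, each by computing $\Ot(m^3/\epsilon^3)$ Gomory--Hu trees.

\paragraph{Fast algorithms for uniform requirements.}
When all pairs of vertices have the same requirement, the relaxation can be approximated in near-linear time \citep{CQ17,CHNSSY22}, and integral solutions can be obtained from packings of arborescences; see \citet{Zhou26} for a recent algorithm. \citet{CML24} give parallel and distributed algorithms for requirements in $\{0,1\}$. These results do not cover general requirements.

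\paragraph{Techniques from earlier work.}
The clustering in Section~\ref{sec:links} is a batched variant of the gluttonous Steiner Forest algorithm analyzed by \citet{GK15}. The idea of charging merges to long pieces deleted from an optimal forest is theirs; we include a proof for the variant that we need. The lower bound in Section~\ref{sec:lower} is a packing of moats in the sense of \citet{AKR95} and \citet{GW95}. \citet{AEPV24} analyze the device of setting the cost of a designated set of items to zero, running a standard algorithm, and accounting for that set separately. Their set is a prediction, whereas ours is a union of balls that changes over time. The geometric prices and the phases in Section~\ref{sec:walks} follow the multiplicative weights schemes of \citet{GK07} and \citet{Fleischer00}. Rounding flows along Euler tours is also standard, see, e.g., \citet{Cohen95}.

\section{Anchors and links}
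\label{sec:links}

\subsection{Preliminaries}

Let $U\ge2$ be an upper bound on all costs and requirements. The notation $\Ot$ hides factors polynomial in $\log(mkU)$. We write $\dist$ for the shortest-path distance in $G$, and $\lambda_H(u,v)$ for the maximum number of edge-disjoint paths between $u$ and $v$ in a multigraph $H$, with $\lambda_H(u,u)=\infty$. Vertices $u,v$ are \emph{$r$-connected} in $H$ if $\lambda_H(u,v)\ge r$. This is an equivalence relation, and we call its classes \emph{$r$-classes}. A \emph{scale} is a number in $\{1,16,16^2,\dots\}$.

We first normalize the instance. We buy $U$ copies of each edge of cost zero, contract these edges, and drop the demands whose endpoints now coincide. If any demands remain, we round each requirement up to a scale, which increases $\LP$ by a factor of at most $16$. Finally, we multiply all costs by $32k$. From now on $\LP$ refers to the normalized instance, which satisfies
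\begin{equation}\label{eq:normal}
\dist(u,v)>16\ \text{ for all }u\ne v,\qquad\text{and}\qquad \LP\ge 2k\cdot\max_i r_i .
\end{equation}
The distinct values of the requirements are called \emph{levels}. We use two classical facts.

\begin{proposition}[\citealp{AKR95,GW95}]\label{prop:gap}
If all requirements are equal to $1$, there is a feasible forest whose cost is at most twice the value of the cut relaxation.
\end{proposition}

\begin{proposition}[\citealp{Mehlhorn88}]\label{prop:mehlhorn}
Given a graph and a subset of its vertices, one can find in near-linear time a minimum spanning tree of the shortest-path metric on that subset. Each edge of the tree is represented by a shortest path that consists of one graph edge and two paths to roots in a common shortest-path forest.
\end{proposition}

\subsection{The clustering algorithm}

We treat each level $r$ separately, and we do not buy anything yet. The \emph{terminals} are the endpoints of the demands of level $r$, and the two endpoints of such a demand are \emph{mates}. Algorithm~\ref{alg:links} maintains a partition of the terminals into \emph{clusters}. A cluster is \emph{active} if it contains a terminal but misses one of its mates. The rounds are indexed by scales. We write $\Cc_D$ for the partition at the start of round $D$, and $G_D$ for the graph obtained from $G$ by identifying each cluster of $\Cc_D$ to a single vertex.

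\begin{algorithm2e}[ht]
\caption{Clustering the terminals of level $r$}\label{alg:links}
$D:=1$, and let $\Cc_1$ consist of singletons\;
\While{$\Cc_D$ has an active cluster}{
  Call two active clusters \emph{close} if their distance in $G_D$ is at most $256D$\;
  Find a maximal forest in the graph of close pairs, and call its components \emph{groups}\;
  For each edge of this forest, record a shortest path in $G_D$ between its two clusters\;
  Obtain $\Cc_{16D}$ from $\Cc_D$ by merging each group into one cluster\;
  $D:=16D$\;
}
\end{algorithm2e}

After the run, let $\tau(v)$ be the largest $D$ such that $\Cc_D$ separates the terminal $v$ from one of its mates. Order the terminals by non-decreasing $\tau$, breaking ties in a fixed way, and call the last terminal of each cluster its \emph{leader}. A cluster of $\Cc_D$ is active exactly when its leader $v$ has $\tau(v)\ge D$.

For every terminal $v$ we create an \emph{anchor} $a$, located at $v$, with level $r_a:=r$. Its \emph{reach} $d_a$ is the largest $D$ such that $v$ leads an active cluster of $\Cc_D$. This is well defined because all clusters of $\Cc_1$ are active. Over all levels there are at most $2k$ anchors. We use the same symbol for an anchor and its location, although anchors of different levels may share a location.

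For every forest edge found in round $D$ we create a \emph{link} of level $r$ and round $D$. Its \emph{ends} are the anchors of the leaders of its two clusters, and its \emph{route} is the edge set of the recorded path.

\begin{theorem}\label{thm:links}
The anchors and links of all levels can be computed in time $\Ot(m+k)$, with the routes represented as in Proposition~\ref{prop:mehlhorn}. They have the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item Distinct anchors $a,b$ of the same level satisfy $\dist(a,b)>16\min\{d_a,d_b\}$.
\item Every anchor $a$ has a mate, in a demand of level $r_a$, at distance more than $16d_a$.
\item The total reach of all anchors is $\sum_a d_a\le12\,\LP$.
\item Both ends of a link of round $D$ have reach at least $D$, and its route costs at most $256D$.
\item Call a link of level $r$ \emph{satisfied} in a multigraph $H$ if its ends are $r$-connected. A link is satisfied whenever $H$ contains $r$ copies of its route and all links of the same level and earlier rounds are satisfied. If all links are satisfied, then $H$ is feasible.
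\end{enumerate}
\end{theorem}

\subsection{Analysis}

We keep the level $r$ fixed.

\begin{observation}\label{obs:far}
Distinct active clusters of $\Cc_D$ are at distance more than $16D$ in $G_D$.
\end{observation}
\begin{proof}
For $D=1$ this follows from \eqref{eq:normal}. Every active cluster of $\Cc_{16D}$ comes from a group of round $D$. Follow a shortest path in $G_{16D}$ from one such cluster to another, and stop at the first vertex that comes from a different group. This gives a path in $G_D$ between active clusters of different groups, so its cost exceeds $256D$.
\end{proof}

There is never exactly one active cluster, so the algorithm stops once $16D$ exceeds the diameter of $G$. Let $N_D$ be the number of active clusters of $\Cc_D$. Let $\OPT_D$ be the minimum cost of a forest in $G_D$ that connects all pairs of mates.

\begin{lemma}\label{lem:drop}
For every round $D$ we have $\OPT_{16D}\le\OPT_D-D\,(N_D/4-N_{16D})$.
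\end{lemma}
\begin{proof}
Let $F$ be an optimal forest in $G_D$. It contains all active clusters, and all its leaves are active clusters. Cut $F$ into \emph{segments} at the active clusters and at the vertices of degree at least three. We regard $F$ as a forest whose edges are the segments. There are fewer than $2N_D$ of them. Call a segment \emph{short} if it costs less than $D$, and \emph{long} otherwise.

An active cluster is \emph{crowded} if a path of short segments joins it to another active cluster. By Observation~\ref{obs:far}, such a path has more than $16$ segments. Assign the first eight of them to the cluster. They lie within distance less than $8D$ from it, so by the same observation no segment is assigned twice. Hence at most $N_D/4$ clusters are crowded.

For a multigraph, let $\gamma$ denote the number of edges minus the size of a maximal forest. Identifying two vertices increases $\gamma$ by one if they are in the same component, and otherwise leaves it unchanged. Let $F'$ arise from $F$ by identifying the members of each group, and let $F'_{\mathrm{short}}$ consist of its short segments. We claim that
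\begin{equation}\label{eq:cycles}
\gamma(F'_{\mathrm{short}})\le N_D/4\qquad\text{and}\qquad\gamma(F')\ge N_D/2-N_{16D}.
\end{equation}

For the first bound, start from the short segments of $F$ and identify the uncrowded members of each group. Each of them is the only active cluster in its component, so $\gamma$ stays zero. At most one further identification is needed for each crowded cluster.

For the second bound, additionally identify all $N_{16D}$ groups that remain active. This increases $\gamma$ by at most $N_{16D}$. Every active cluster $A$ of $\Cc_D$ has a demand leading to another active cluster $A'$, which lies in the same tree of $F$. Either $A$ and $A'$ belong to the same group, or both of their groups remain active. In both cases they are now identified. Thus the active clusters split into sets of size at least two, each contained in one tree of $F$ and identified to one vertex. A set of size $s$ contributes $s-1\ge s/2$ to $\gamma$, and the remaining identifications do not decrease $\gamma$. This proves \eqref{eq:cycles}.

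Extend a maximal forest of $F'_{\mathrm{short}}$ to a maximal forest of $F'$. The result connects all pairs of mates in $G_{16D}$. It omits $\gamma(F')-\gamma(F'_{\mathrm{short}})\ge N_D/4-N_{16D}$ long segments, each of cost at least $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
In each round we apply Proposition~\ref{prop:mehlhorn} to the active clusters in $G_D$ and keep the tree edges of cost at most $256D$. The numbers of levels and rounds are logarithmic, which gives the running time.

A terminal that leads an active cluster in some round does so in all earlier rounds as well. Hence, for $D=\min\{d_a,d_b\}$, the anchors in (a) lead distinct active clusters of $\Cc_D$. Distances in $G$ are at least those in $G_D$, so (a) follows from Observation~\ref{obs:far}. Similarly, $\tau(a)\ge d_a$, so $a$ and one of its mates lie in distinct active clusters of $\Cc_{d_a}$. This gives (b).

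For (c), summing Lemma~\ref{lem:drop} over all rounds yields
\[
\OPT_1\ge\sum_D D\,(N_D/4-N_{16D})\ge\Big(\frac14-\frac1{16}\Big)\sum_D D N_D .
\]
Dividing an optimal solution of \eqref{eq:lp} by $r$ and using Proposition~\ref{prop:gap}, we get $\OPT_1\le2\,\LP/r$. At most $N_D$ anchors of level $r$ have reach $D$, so the total reach of this level is at most $\frac{32}{3}\LP/r$. The sum over all levels is at most $\frac{32}{3}\cdot\frac{16}{15}\LP\le12\,\LP$.

Property (d) holds by construction. For (e), note that the links of the rounds before $D$ connect each cluster of $\Cc_D$. If they are satisfied, each such cluster lies in one $r$-class of $H$. The endpoints of an edge with $r$ copies also lie in one $r$-class, so the first claim follows by transitivity along the recorded path. The second claim holds because in the end any two mates share a cluster.
\end{proof}

\section{A lower bound from discounted costs}
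\label{sec:lower}

We now view every edge $e$ as an interval of length $c(e)$. For an anchor $a$ and a scale $\rho\le d_a$, let $B(a,\rho)$ be the set of points at distance at most $\rho$ from $a$. For a fixed level and a fixed $\rho$, these balls are pairwise disjoint by Theorem~\ref{thm:links}(a). Each of them meets an edge only in intervals that contain an endpoint of the edge, so together they have at most two boundary points inside each edge.

For all such $a$ and $\rho$, we subdivide $G$ at every point at distance exactly $\rho$ from $a$. The new graph has $\Ot(m)$ edges, its costs are positive integers, and every ball is a subgraph. Distances and $\LP$ do not change. A solution in the subdivided graph is mapped back by giving each original edge the minimum multiplicity of its pieces. This preserves the connectivity between original vertices and does not increase the cost. From now on, $G$ denotes the subdivided graph.

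Suppose that every anchor $z$ has a \emph{radius} $\rho_z$, which is either zero or a scale at most $d_z$. For a scale $D$, define the \emph{discounted cost}
\[
c_D(e):=\begin{cases}
0&\text{if $e$ lies in $B(z,\rho_z)$ for some anchor $z$ with $\rho_z>0$ and $d_z\le D$,}\\
c(e)&\text{otherwise.}
\end{cases}
\]

\begin{definition}[Blocking radii]
An anchor $a$ is \emph{blocked at scale} $D\le d_a$ if every walk from $a$ to a vertex $v$ with $\dist(a,v)=D$ has $c_D$-cost at least $D/2$. The radii are \emph{blocking} if every anchor $a$ is blocked at every scale $D\le d_a$.
\end{definition}

A feasible solution pays at least $r_a\rho_a$ inside $B(a,\rho_a)$. These payments cannot simply be added up, because balls of different levels overlap. The next theorem shows that for blocking radii the overlaps cost only a constant factor. It is the reason why our approximation ratio does not depend on the number of levels.

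\begin{theorem}\label{thm:lower}
If the radii are blocking, then $\sum_a r_a\rho_a\le4\,\LP$.
\end{theorem}

The blocking condition at scale $\rho_a$ controls the smaller balls that meet $B(a,\rho_a)$, except for those whose anchors have a large reach. We handle these by discarding some anchors. We say that $z$ is \emph{shadowed} by $b$ if, for some integer $j\ge1$,
\[
\rho_z=\rho_b>0,\qquad r_b=16^{j}r_z,\qquad\text{and}\qquad\dist(z,b)\le4\min\{d_z,16^{j}\rho_z\}.
\]
Let $K$ be the set of anchors of positive radius that are not shadowed by any anchor.

\begin{lemma}\label{lem:shadow}
We have $\sum_{a\in K}r_a\rho_a\ge\frac67\sum_a r_a\rho_a$.
\end{lemma}
\begin{proof}
Fix $b$ and $j$. For an anchor $z$ shadowed by $b$ with this $j$, the number $M=\min\{d_z,16^j\rho_z\}$ is one of the $j+1$ scales between $\rho_b$ and $16^j\rho_b$. Two such anchors with the same $M$ would have the same level, reach at least $M$, and distance at most $8M$, contradicting Theorem~\ref{thm:links}(a). Therefore the sum of $r_z\rho_z$ over all anchors shadowed by $b$ is at most
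\[
r_b\rho_b\sum_{j\ge1}\frac{j+1}{16^{j}}=\frac{31}{225}\,r_b\rho_b\le\frac17\,r_b\rho_b .
\]
It remains to sum over all anchors $b$.
\end{proof}

For $a\in K$, call $z\in K\setminus\{a\}$ an \emph{intruder} of $a$ if $\rho_z\le\rho_a<d_z$ and $B(z,\rho_z)$ meets $B(a,\rho_a)$.

\begin{lemma}\label{lem:intruders}
For every $a\in K$, the radii of the intruders of $a$ sum to at most $\rho_a/12$.
\end{lemma}
\begin{proof}
Let $I$ consist of $a$ and its intruders. All members of $I$ have reach at least $\rho_a$, and their mutual distances are at most $4\rho_a$. By Theorem~\ref{thm:links}(a), their levels are distinct.

Suppose that $z,b\in I$ have the same radius $16^{-i}\rho_a$, and that $r_b=16^jr_z$ with $j\ge1$. If $j\ge i$, then $\dist(z,b)\le4\rho_a\le4\min\{d_z,16^j\rho_z\}$, so $z$ is shadowed, which contradicts $z\in K$. Hence $j<i$. It follows that $a$ is the only member of $I$ with radius $\rho_a$, and that for $i\ge1$ at most $i$ members have radius $16^{-i}\rho_a$. The sum in question is thus at most $\rho_a\sum_{i\ge1}i\,16^{-i}=\frac{16}{225}\rho_a\le\rho_a/12$.
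\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $a\in K$, let $E_a$ be the set of edges of $B(a,\rho_a)$ that lie in no ball $B(z,\rho_z)$ with $z\in K\setminus\{a\}$ and $\rho_z\le\rho_a$. These sets are pairwise disjoint. Let $\bar a$ be the mate of $a$ from Theorem~\ref{thm:links}(b). We claim that every path $P$ from $a$ to $\bar a$ satisfies
\begin{equation}\label{eq:own}
c(P\cap E_a)\ge\rho_a/3 .
\end{equation}

Put $D:=\rho_a$, and cut $P$ at its first vertex at distance $D$ from $a$. The resulting walk lies in $B(a,\rho_a)$. Now consider the intruders $z$ of $a$ one by one. If the current walk meets $B(z,\rho_z)$, replace the part between its first and last vertex in that ball by two shortest paths through $z$, of total cost at most $2\rho_z$. The endpoints of the walk do not change, and by Lemma~\ref{lem:intruders} all inserted paths together cost at most $D/6$.

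An edge of $P$ that survives these replacements lies in no intruder's ball. If it is not in $E_a$, it lies in $B(z,\rho_z)$ for some $z\in K\setminus\{a\}$ with $\rho_z\le\rho_a$ that is not an intruder. Then $d_z\le D$, and the edge has $c_D$-cost zero. Thus the final walk has $c_D$-cost at most $c(P\cap E_a)+D/6$. Since $a$ is blocked at scale $D$, this is at least $D/2$, which proves \eqref{eq:own}.

Let $x$ be an optimal solution of \eqref{eq:lp}. By the max-flow min-cut theorem, the capacities $x$ support a flow of value $r_a$ from $a$ to $\bar a$. Decomposing it into paths and using \eqref{eq:own}, we get $\sum_{e\in E_a}c(e)x(e)\ge r_a\rho_a/3$. Hence $\sum_{a\in K}r_a\rho_a\le3\,\LP$, and Lemma~\ref{lem:shadow} gives $\sum_ar_a\rho_a\le\frac72\LP$.
\end{proof}

\section{Covering anchors by long walks}
\label{sec:walks}

In this section we build the first part of our solution.

\begin{theorem}\label{thm:walks}
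One can deterministically compute a multigraph $H_0$ for which there is a family of walks in $G$, possibly with repetitions and each with a \emph{weight}, such that:
\begin{enumerate}[label=(\alph*),nosep]
\item $H_0$ has one copy of an edge for each traversal of that edge by a walk;
\item the weight of each walk is at least its cost, and the total weight is at most $1330\,\LP$;
\item every anchor $z$ lies on at least $2r_z$ walks of weight at least $d_z$.
\end{enumerate}
The computation consists of $\Ot(1)$ minimum-cost circulations in networks of size $\Ot(m+k)$, and $\Ot(m+k)$ additional time.
\end{theorem}

Every anchor $z$ keeps a stack of \emph{tokens}, which it spends on attracting walks. The $p$-th token from the bottom has \emph{value} $16^{\lceil p/r_z\rceil-1}$. In other words, the first $r_z$ tokens have value $1$, the next $r_z$ have value $16$, and so on. We store only the height of the stack. The radius $\rho_z$ is the value of the top token, or zero if the stack is empty. An anchor that is rarely visited accumulates tokens, and so offers a larger discount.

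Let $r$ be a level and $D$ a scale such that the set $A$ of anchors with level $r$ and reach at least $D$ is nonempty. The directed network $\mathcal N(r,D)$ contains the vertices of $G$, a source $\sigma$, a sink $\sigma'$, and the following arcs and auxiliary nodes.
\begin{itemize}[leftmargin=*]
\item Each edge $e$ of $G$ gives two opposite \emph{graph arcs} of cost $c(e)$.
\item There is an arc from $\sigma$ to each $a\in A$, and an arc to $\sigma'$ from each vertex $v$ with $\dist(v,A)\ge D$. The \emph{return arc} $(\sigma',\sigma)$ has cost $-D/2$.
\item Each anchor $z$ with $d_z\le D$, of any level, has a \emph{hub arc} $h_z=(\zin,\zout)$ of cost $1/(5k)$. For each value $\rho$ that occurs $q>0$ times in its stack, there are two \emph{gates} $(\zin_\rho,\zin)$ and $(\zout,\zout_\rho)$ of capacity $q$, and \emph{access arcs} $(v,\zin_\rho)$ and $(\zout_\rho,v)$ for all vertices $v\in B(z,\rho)$.
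\end{itemize}
All unspecified costs are zero. All unspecified capacities exceed the total number of tokens by one.

Besides its cost, each arc has a \emph{length} $\ell$, which records what we really pay for using it. The length is $c(e)$ for a graph arc, $\dist(v,z)$ for an access arc, and zero otherwise. For a circulation $f$ we write $\ell(f)=\sum_e\ell(e)f(e)$. A path from $\sigma$ to $\sigma'$ defines a walk in $G$: whenever the path goes from $u$ to $v$ through $h_z$, the walk follows shortest paths from $u$ to $z$ and from $z$ to $v$. The cost of this walk equals the length of the path.

Let $L$ be the smallest number in $\{1,2,4,\dots\}$ with $16^L\ge\max_zd_z$. Algorithm~\ref{alg:flows} finds about $L$ times more walks than we need. We set $f(h_z)=0$ when $h_z$ is not present in the network of $f$.

\begin{algorithm2e}[ht]
\caption{Collecting flows}\label{alg:flows}
Start with all stacks empty\;
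\For{phase $=1,\dots,5L$}{
  Push $r_z$ tokens on the stack of every anchor $z$\;
  \ForEach{level $r$ and scale $D$ such that some anchor of level $r$ has reach at least $D$}{
    Compute and store an integral minimum-cost circulation $f$ in $\mathcal N(r,D)$\;
    Pop $f(h_z)$ tokens from the stack of every anchor $z$\;
  }
}
\Return{the stored circulations $f_1,\dots,f_T$}\;
\end{algorithm2e}

\subsection{Analysis}

The gates ensure that $f(h_z)$ never exceeds the height of the stack of $z$. We first analyze a single circulation.

\begin{lemma}\label{lem:step}
Suppose that $\rho_z\le d_z$ for all anchors $z$, and let $f$ be an integral minimum-cost circulation in $\mathcal N(r,D)$.
\begin{enumerate}[label=(\alph*),nosep]
\item The support of $f$ without the return arc is acyclic, and every path from $\sigma$ to $\sigma'$ in it has length at least $D$.
\item The length $\ell(f)$ is at most four times the total value of the popped tokens.
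\item After the tokens are popped, every $a\in A$ is blocked at scale $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
By optimality, no directed cycle in the support of $f$ has positive cost. A cycle that avoids the return arc contains a graph arc or a hub arc, so its cost is positive. A path from $\sigma$ to $\sigma'$ defines a walk from $A$ to a vertex at distance at least $D$ from $A$. This proves (a).

Decompose $f$ into unit paths from $\sigma$ to $\sigma'$, each closed by the return arc. Each path costs at most $D/2$, so its graph arcs have length at most $D/2$. By (a), the access arcs then account for at least half of its length. A unit of flow through a gate of value $\rho$ uses an access arc of length at most $\rho$. By the choice of the gate capacities, the total length of the flow on the access arcs leading to $h_z$ is at most the value of the top $f(h_z)$ tokens of $z$. The same holds for the access arcs leading away from $h_z$. This proves (b). It also shows that every path uses a hub arc. Hence the number of paths is at most the number of tokens, and only gates can be saturated.

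For (c), consider an anchor $z$ with $d_z\le D$ whose new radius $\rho_z$ is positive. Before popping, its stack had more than $f(h_z)$ tokens of value at least $\rho_z$. Hence, on each side of $h_z$, some gate of value at least $\rho_z$ is unsaturated. So we can move between any two vertices of $B(z,\rho_z)$ along unsaturated arcs, paying only for $h_z$.

Suppose that some $a\in A$ has a walk of $c_D$-cost less than $D/2$ to a vertex $v$ with $\dist(a,v)=D$. This cost is an integer, so it is at most $(D-1)/2$. By Theorem~\ref{thm:links}(a), $v$ is at distance more than $15D$ from the other anchors of $A$, so the arc $(v,\sigma')$ exists. Replace each discounted edge of the walk by a passage through a hub as above, and delete cycles. We obtain a simple path of unsaturated arcs from $\sigma$ to $\sigma'$. It uses at most $2k$ hub arcs, so its cost is at most $(D-1)/2+2/5<D/2$. Together with the return arc it forms an unsaturated cycle of negative cost, which contradicts the optimality of $f$.
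\end{proof}

\begin{lemma}\label{lem:flows}
Throughout Algorithm~\ref{alg:flows} we have $\rho_z\le d_z$ for all anchors $z$. The output satisfies
\[
\sum_t\ell(f_t)\le1300\,L\cdot\LP,\qquad\text{and}\qquad4Lr_z\le\sum_tf_t(h_z)\le5Lr_z\quad\text{for every anchor }z.
\]
\end{lemma}
\begin{proof}
We show by induction that before and after every phase the radii are blocking and satisfy $\rho_z<d_z$. This holds initially, when all radii are zero. Pushing $r_z$ tokens changes $\rho_z$ to $\max\{1,16\rho_z\}\le d_z$. During the rest of the phase the radii only decrease, so Lemma~\ref{lem:step} applies to every circulation, and an anchor that becomes blocked at some scale stays blocked at that scale. Hence the radii are blocking at the end of the phase. If we then had $\rho_z=d_z$, a shortest path from $z$ towards the mate from Theorem~\ref{thm:links}(b) would reach distance $d_z$ at $c_{d_z}$-cost zero. This is impossible, which completes the induction.

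By Theorem~\ref{thm:lower} and \eqref{eq:normal}, the total value of the tokens pushed in one phase is at most
\[
\sum_zr_z\max\{1,16\rho_z\}\le\sum_zr_z+16\sum_zr_z\rho_z\le65\,\LP,
\]
where the radii are those before the phase. Lemma~\ref{lem:step}(b) gives $\sum_t\ell(f_t)\le4\cdot5L\cdot65\,\LP$.

Finally, $z$ receives $5Lr_z$ tokens in total. At the end $\rho_z<d_z\le16^L$, so at most $Lr_z$ of them remain. The number of popped tokens is $\sum_tf_t(h_z)$.
\end{proof}

\subsection{Rounding the flows}

It remains to divide the circulations by $L$ and make them integral again. Let $\mu_z:=\frac1L\sum_tf_t(h_z)$, so that $4r_z\le\mu_z\le5r_z$.

\begin{lemma}\label{lem:round}
In time $\Ot(m+k)$ one can deterministically find integral circulations $g_1,\dots,g_T$, where the support of $g_t$ is contained in that of $f_t$, such that the numbers $X_z:=\sum_tg_t(h_z)$ satisfy
\[
\Psi:=\sum_t\ell(g_t)+\sum_z\frac{d_z}{2r_z}(X_z-\mu_z)^2\le1330\,\LP .
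\]
\end{lemma}
\begin{proof}
We first describe a randomized procedure, which we apply to each $t$ independently. Start with $y_t:=f_t/L$. For $\beta=\frac1L,\frac2L,\frac4L,\dots,\frac12$, all values of $y_t$ are multiples of $\beta$. By flow conservation, the arcs carrying odd multiples of $\beta$ form an undirected graph with even degrees. Partition this graph into closed trails. For each trail, pick one of its two directions uniformly at random and send $\beta$ units around it, increasing $y_t$ on forward arcs and decreasing it on backward arcs. Afterwards all values are multiples of $2\beta$. Let $g_t$ be the final circulation.

Integer values never change, no value jumps over an integer, and expectations are preserved. Thus, given the state at any moment, $g_t(e)$ is $\lfloor y_t(e)\rfloor$ or $\lceil y_t(e)\rceil$ and has mean $y_t(e)$. Its variance is $\nu(y_t(e))$, where $\nu(y):=(y-\lfloor y\rfloor)(\lceil y\rceil-y)\le y$. By independence of the circulations, the conditional expectation of $\Psi$ equals
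\begin{equation}\label{eq:estimator}
\sum_t\ell(y_t)+\sum_z\frac{d_z}{2r_z}\bigg(\Big(\sum_ty_t(h_z)-\mu_z\Big)^2+\sum_t\nu\big(y_t(h_z)\big)\bigg).
\end{equation}
Initially the squares vanish. By Lemma~\ref{lem:flows} and Theorem~\ref{thm:links}(c), the initial value is at most
\[
1300\,\LP+\sum_z\frac{d_z}{2r_z}\cdot5r_z\le1330\,\LP .
\]
To make the procedure deterministic, we choose for each trail a direction that does not increase \eqref{eq:estimator}. If we maintain the sums $\sum_ty_t(h_z)$, this takes a constant number of arithmetic operations per arc of the trail. All denominators are powers of two with $O(\log(mkU))$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
By Lemma~\ref{lem:step}(a), each $g_t$ without the return arc decomposes into simple unit paths from $\sigma$ to $\sigma'$. Take the corresponding walks, let the weight of each be its cost, and define $H_0$ by (a). A path in $\mathcal N(r,D)$ that uses $h_z$ does so only once, and its length is at least $D\ge d_z$. Hence $z$ lies on at least $X_z$ walks of weight at least $d_z$.

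For each anchor with $X_z<2r_z$, add $2r_z$ walks that consist of the single vertex $z$, and give each of them weight $d_z$. They do not change $H_0$, and they ensure (c). For such an anchor $\mu_z-X_z>2r_z$, so its term in $\Psi$ exceeds the added weight $2r_zd_z$. The total weight is therefore at most $\Psi$, and (b) follows from Lemma~\ref{lem:round}.

There are $T=O(\log^3(mkU))$ circulations. For each level and each radius, the balls are disjoint and can be found, together with their shortest-path trees, by one run of Dijkstra's algorithm. In particular, each network has size $\Ot(m+k)$. We do not list the walks. To obtain the multiplicities in $H_0$, we add the flow on the graph arcs directly, and we add the flow on the access arcs by computing subtree sums in the shortest-path trees.
\end{proof}

\section{Completing the network}
\label{sec:complete}

The walks need not lead to the mates of their anchors, so $H_0$ may be infeasible. Algorithm~\ref{alg:main} repairs it by buying those links that are still needed.

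\begin{algorithm2e}[ht]
\caption{Steiner Network}\label{alg:main}
Normalize the instance and compute the anchors and links by Theorem~\ref{thm:links}\;
Compute $H_0$ by Theorem~\ref{thm:walks}, and set $H:=H_0$\;
\ForEach{level $r$}{
  Let $\mathcal P$ be the partition of the vertices into the $r$-classes of $H_0$\;
  \ForEach{link of level $r$, in the order of non-decreasing rounds}{
    \If{its ends lie in different parts of $\mathcal P$}{
      Add $r$ copies of its route to $H$, and merge the two parts\;
    }
  }
}
\Return{$H$, mapped back to the input graph}\;
\end{algorithm2e}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:main} is a deterministic polynomial-time algorithm that returns a feasible solution to Steiner Network whose cost is at most $10^7$ times the value of the cut relaxation of the input instance. If the costs and requirements are bounded by a polynomial in $n$, it runs in time $(m+k)^{1+o(1)}$.
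\end{theorem}

\subsection{Analysis}

We need Gomory--Hu trees for a subset of the vertices, see, e.g., \citet[Section~15.4]{Schrijver03}, and two algorithmic results.

\begin{proposition}[\citealp{GH61}]\label{prop:gh}
For every graph with non-negative edge capacities and every nonempty set $Z$ of its vertices, there are a tree on $Z$ and a map $\phi$ from the vertices to $Z$, equal to the identity on $Z$, with the following property. For every tree edge $zz'$, the preimages under $\phi$ of the two sides of this edge form a minimum cut between $z$ and $z'$.
\end{proposition}

\begin{proposition}[\citealp{BCK23,AKL25}]\label{prop:fast}
In a graph with $m$ edges and polynomially bounded integer data, an integral minimum-cost circulation and a Gomory--Hu tree on all vertices can each be computed deterministically in time $m^{1+o(1)}$.
\end{proposition}

Let $q_{r,D}$ be the number of links of level $r$ and round $D$ that Algorithm~\ref{alg:main} buys. Let $W_D$ be the number of walks of weight at least $D$ in the family from Theorem~\ref{thm:walks}. Poorly connected anchors cannot share many walks, and the next lemma uses this to charge the links of all levels to the same walks.

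\begin{lemma}\label{lem:count}
For every scale $D$ we have $\sum_rr\,q_{r,D}\le\frac{16}{15}W_D$.
\end{lemma}
\begin{proof}
We may assume that some anchor has reach at least $D$, since otherwise there are no links of round $D$. Go through these anchors in the order of non-increasing level, and put $z$ into a set $Z$ unless it is $r_z$-connected in $H_0$ to an anchor already in $Z$. Then
\begin{equation}\label{eq:weak}
\lambda_{H_0}(z,z')<\min\{r_z,r_{z'}\}\qquad\text{for all distinct }z,z'\in Z.
\end{equation}
In particular, the members of $Z$ have distinct locations. Write $r(Z):=\sum_{z\in Z}r_z$.

The bought links of level $r$ and round $D$ form a forest on the $r$-classes of $H_0$. By Theorem~\ref{thm:links}(d), every class that they touch contains an anchor of level $r$ and reach at least $D$. By the choice of $Z$, it also contains a member of $Z$ of level at least $r$. Hence $q_{r,D}\le|\{z\in Z\mid r_z\ge r\}|$. Since the levels are powers of $16$, we get
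\[
\sum_rr\,q_{r,D}\le\sum_{z\in Z}\ \sum_{r\le r_z}r\le\frac{16}{15}\,r(Z).
\]

It remains to show that $r(Z)\le W_D$. Apply Proposition~\ref{prop:gh} to $H_0$ and $Z$, root the tree, and charge each tree edge to its lower endpoint. By \eqref{eq:weak}, the sizes of the $|Z|-1$ cuts sum to at most $r(Z)$.

Let $\mathcal W$ consist of the walks of weight at least $D$ that visit $Z$, and let $s(w)$ be the number of distinct members of $Z$ on a walk $w$. This walk crosses the cut of every edge in the subtree spanned by these members, so it crosses at least $s(w)-1$ of the cuts. Different walks use different copies of the edges, and therefore $\sum_{w\in\mathcal W}(s(w)-1)\le r(Z)$. On the other hand, Theorem~\ref{thm:walks}(c) gives $\sum_{w\in\mathcal W}s(w)\ge2r(Z)$. Subtracting, we obtain $W_D\ge|\mathcal W|\ge r(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a level $r$. We claim that after each link is scanned, all scanned links are satisfied and each part of $\mathcal P$ lies in one $r$-class of $H$. Indeed, by induction, a skipped link has both ends in one part, and a bought link is satisfied by Theorem~\ref{thm:links}(e). Thus all links are satisfied in the end, and $H$ is feasible.

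A walk of weight $\omega$ contributes at most $\frac{16}{15}\omega$ to $\sum_DD\,W_D$. By Theorem~\ref{thm:links}(d), Lemma~\ref{lem:count}, and Theorem~\ref{thm:walks}(b), the bought links cost at most
\[
\sum_D256D\sum_rr\,q_{r,D}\le256\cdot\frac{16}{15}\sum_DD\,W_D\le256\cdot\Big(\frac{16}{15}\Big)^2\cdot1330\,\LP\le292\cdot1330\,\LP .
\]
The multigraph $H_0$ costs at most $1330\,\LP$. Including the factor $16$ lost in the normalization, the ratio is at most $16\cdot293\cdot1330<6.3\cdot10^6$.

The $r$-classes of $H_0$ for all levels can be read off one Gomory--Hu tree. The routes bought in one level and round are added in linear time, by subtree sums in the forest from Proposition~\ref{prop:mehlhorn}. The whole algorithm thus consists of $\Ot(1)$ minimum-cost circulations and one Gomory--Hu tree, all in graphs of size $\Ot(m+k)$, and $\Ot(m+k)$ further work. After the arc costs are multiplied by $5k$, all their data are integers of magnitude $(mkU)^{O(1)}$. Classical flow algorithms give a polynomial running time for any $U$, and Proposition~\ref{prop:fast} gives the almost-linear bound.
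\end{proof}

\subsection{Further applications}

\paragraph{Proper functions.}
A function $f\colon2^V\to\mathbb Z_{\ge0}$ is \emph{proper} if $f(V)=0$, $f(S)=f(V\setminus S)$ for all $S$, and $f(S\cup S')\le\max\{f(S),f(S')\}$ for all disjoint $S,S'$. A vector $x\ge0$ \emph{covers} $f$ if $x(\delta(S))\ge f(S)$ for all $S\subseteq V$. The problem studied by \citet{FKPS16} is to find a cheapest integral cover. Applying the following corollary to an optimal fractional cover, or to the output of their approximation scheme for the relaxation, answers their question. The reduction uses a known property of proper functions and Gomory--Hu trees \citep{GGW98}, whose short proof we repeat.

\begin{corollary}\label{cor:proper}
Given a rational vector $x$ that covers a proper function $f$, one can find in polynomial time an integral cover of $f$ of cost at most $10^7\sum_ec(e)x(e)$, using one Gomory--Hu tree and one run of Algorithm~\ref{alg:main}.
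\end{corollary}
\begin{proof}
Compute a Gomory--Hu tree on $V$ for the capacities $x$, and let $S_e$ be one side of a tree edge $e=uv$. For each tree edge create the demand $(u,v,\lfloor x(\delta(S_e))\rfloor)$, omitting zero requirements. Since $S_e$ is a minimum cut between $u$ and $v$, the vector $x$ is feasible for the cut relaxation of these demands. Theorem~\ref{thm:main} gives a multigraph $H$ of the claimed cost that satisfies them.

Let $\emptyset\ne S\subsetneq V$. For some component $C$ of the subforest induced by $S$ we have $f(S)\le f(C)$. The set $V\setminus C$ is a disjoint union of sides of tree edges leaving $S$. Hence $f(S)\le f(V\setminus C)\le f(S_e)$ for some tree edge $e=uv$ with exactly one endpoint in $S$. As $f(S_e)$ is an integer, $f(S_e)\le\lfloor x(\delta(S_e))\rfloor\le\lambda_H(u,v)$. Thus at least $f(S)$ edges of $H$ leave $S$.
\end{proof}

\paragraph{Parallel implementation.}
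The deterministic choice of directions in Lemma~\ref{lem:round} is sequential, but random directions work as well.

\begin{corollary}\label{cor:rnc}
Steiner Network with polynomially bounded costs and requirements has an RNC algorithm that returns a $10^7$-approximate solution with high probability.
\end{corollary}
\begin{proof}
Use random directions in Lemma~\ref{lem:round}. For each level, the scan in Algorithm~\ref{alg:main} amounts to finding a minimum spanning forest of the links on the $r$-classes, with the rounds as weights. The algorithm is now a polylogarithmic sequence of computations of the following kinds. Shortest paths, connected components, minimum spanning forests, sorting, and summation are in NC, and so is partitioning an even-degree graph into closed trails \citep{AV84}.

For a minimum-cost circulation, split each arc into parallel unit arcs, and form a bipartite graph with a left and a right copy of each unit arc. Join the left copy of $e$ to its own right copy at cost zero, and to the right copy of each arc leaving the head of $e$ at the cost of $e$. Perfect matchings in this graph describe exactly the integral circulations, with the same costs. After adding a constant to make all weights positive, a minimum-weight perfect matching can be found in RNC \citep{MVV87}. The $r$-classes are obtained by computing maximum flows between all pairs in parallel in the same way.

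By Markov's inequality, $\Psi\le\frac32\cdot1330\,\LP$ with probability at least $1/3$. In that case the proof of Theorem~\ref{thm:main} gives a ratio below $\frac32\cdot6.3\cdot10^6<10^7$. We run $O(\log n)$ independent roundings in parallel and return the cheapest resulting network.
\end{proof}

\section{Discussion}

We showed that for Steiner Network the logarithmic loss of the known fast algorithms can be avoided without iterative rounding, at almost no expense in running time. The most immediate question is how small the ratio can be made in almost-linear time, and in particular whether $2+\epsilon$ is possible. Our analysis loses a constant factor in each of several steps, so tuning its parameters is unlikely to be enough.

A second question concerns the variant in which each edge can be bought only once. We use parallel copies in two places: when many walks are diverted through an anchor along shortest paths, and when a link is bought $r$ times. We do not know whether a constant ratio can be achieved in almost-linear time, or in RNC, without them.

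\end{document}
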